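\documentclass[12pt,a4paper]{amsart}
\allowdisplaybreaks[1]
\usepackage{amssymb,mathtools}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bk}{\mathbf{k}}

\begin{document}

\title{The Chowla--Milnor conjecture for relations of bounded length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rational linear relations among the Hurwitz zeta values $\zeta(k,a/q)$.
We prove the strong Chowla--Milnor conjecture for relations with a bounded number of terms, for all moduli $q\le H$ apart from at most a power of $\log H$ exceptions.
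We also prove that the multiple zeta-star values of Hurwitz type of bounded weight are linearly independent at all rational points outside an equally sparse set.
\end{abstract}

\maketitle

\section{Main result}
For an integer $k\ge2$ and $x\in\C\setminus\Z_{\le0}$, put
\[
 \zeta(k,x)=\sum_{n\ge0}\frac{1}{(n+x)^k}.
\]
The conjecture of Chowla--Chowla \cite{CC} and Milnor \cite{Mil} says that, for $k,q\ge2$, the numbers $\zeta(k,a/q)$ with $1\le a<q$ and $(a,q)=1$ are linearly independent over $\Q$.
Its strong form, due to Gun, Murty, and Rath \cite{GMR}, adds $1$ to this list.
We treat the relations that have a bounded number of terms, and we allow different weights in one relation.

\begin{defn}
Let $k\ge2$ and $r\ge1$.
An integer $q\ge2$ is \emph{$(k,r)$-exceptional} if there are $s\le r$ distinct pairs $(k_j,a_j)$ with $2\le k_j\le k$, $1\le a_j<q$, and $(a_j,q)=1$ such that
\[
 1,\ \zeta(k_1,a_1/q),\ \dots,\ \zeta(k_s,a_s/q)
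\]
are linearly dependent over $\Q$.
\end{defn}

No bound is imposed on the coefficients of the relation.
Throughout, $H\ge3$.

\begin{thm}\label{main1}
For each $r\ge1$ there is a constant $C(r)$ such that, for every $k\ge2$, the number of $(k,r)$-exceptional integers $q\le H$ is $O_{k,r}\bigl((\log H)^{C(r)}\bigr)$.
\end{thm}

\begin{ex}
For all but $O((\log H)^{C(2)})$ moduli $q\le H$, and hence for almost all primes $q$, the following hold for all distinct $a,b\in\{1,\dots,q-1\}$ prime to $q$:
\begin{enumerate}
 \item $\zeta(2,a/q)$ and $\zeta(3,a/q)$ are irrational,
 \item $\zeta(3,a/q)/\zeta(3,b/q)$ is irrational,
 \item $\zeta(2,a/q)-\zeta(2,b/q)$ is irrational.
\end{enumerate}
\end{ex}

Our second result concerns values of higher depth at a single point.
An index $\bk=(k_1,\dots,k_r)\in\Z_{\ge1}^r$ is admissible if $k_1\ge2$ or $r=0$, and its weight is $k_1+\dots+k_r$.
For such an index, put
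\[
 \zeta^\star(\bk;x)=\sum_{n_1\ge\dots\ge n_r\ge0}\frac{1}{(n_1+x)^{k_1}\cdots(n_r+x)^{k_r}},
 \qquad \zeta^\star(\varnothing;x)=1.
\]
At $x=1$ these are the multiple zeta-star values, which satisfy many linear relations, such as $\zeta^\star(2,1;1)=2\zeta^\star(3;1)$.
Very few rational points behave in this way.
Let $X(H)$ be the set of rational numbers in $(0,1]$ with denominator at most $H$, so that $\#X(H)\asymp H^2$.

\begin{thm}\label{main2}
Let $k\ge2$.
\begin{enumerate}
 \item There is a constant $C'(k)$ such that, for all but $O_k((\log H)^{C'(k)})$ points $x\in X(H)$, the $2^{k-1}$ numbers $\zeta^\star(\bk;x)$ with $\bk$ admissible of weight at most $k$ are linearly independent over $\Q$.
 \item The number $\zeta(k,x)$ is irrational for all but $O_k((\log H)^2)$ points $x\in X(H)$.
\end{enumerate}
\end{thm}

\begin{rem}
The full Chowla--Milnor conjecture remains open.
Theorem \ref{main1} does not reach relations with $\varphi(q)$ terms.
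Moreover, our proofs count the exceptions without locating them, so they do not decide any given modulus.
\end{rem}

\begin{rem}
The combinations $\zeta(k,a/q)+(-1)^k\zeta(k,1-a/q)$ with $a<q/2$ and $(a,q)=1$ are algebraic multiples of $\pi^k$, and they are linearly independent by Okada \cite{Oka}; see also \cite{GMR}.
Lai and Li \cite{LL} showed that the combinations with the opposite sign span a space of dimension $\gg\log q$.
Calegari, Dimitrov, and Tang \cite{CDT} proved the strong conjecture for $(k,q)=(2,3)$.
For fixed $k$, we know of no published proof that there are infinitely many $q$ for which all the $\zeta(k,a/q)$ with $(a,q)=1$ are irrational.
\end{rem}

\begin{rem}
We use the determinant method of Bombieri--Pila \cite{BP} and Laurent \cite{Lau}.
Polylogarithmic bounds for rational points on transcendental sets were obtained by Masser \cite{Mas} for the graph of the Riemann zeta function, and by Binyamini, Novikov, and Zak \cite{BNZ} in Pfaffian structures.
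These bounds involve the heights of all coordinates, whereas the height of our relations is unknown.
To get around this, we shift the arguments by integers of size up to $n$.
The logarithmic height of the shifted relation grows at most linearly in $n$, at a rate controlled by $\log q$, and the unknown initial height becomes negligible as $n\to\infty$.
\end{rem}

Section \ref{sec:tools} contains the general lemmas.
Theorem \ref{main1} is proved in Sections \ref{sec:prog} and \ref{sec:count}, and Theorem \ref{main2} in Section \ref{sec:star}.

\section{Determinants and zero estimates}\label{sec:tools}
We write $\varepsilon_1,\dots,\varepsilon_m$ for the standard basis of $\Z^m$ and put $[n]=\{0,1,\dots,n\}$.

\begin{lem}\label{lem:den}
Let $x$ be a rational number with denominator $q$.
\begin{enumerate}
 \item For $0\le\beta\le d$, we have $q^{2d}\binom{x}{\beta}\in\Z$.
 \item If $0<x\le1$, the numbers $1/(x+l)$ with $l\in\Z$, $|l|\le n$, $x+l\ne0$ have a common denominator at most $(3q^2)^{2n+1}$.
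\end{enumerate}
\end{lem}
\begin{proof}
If $p\nmid q$, then $\binom{x}{\beta}\in\Z_p$.
If $p\mid q$, its valuation is at least $-\beta v_p(q)-v_p(\beta!)\ge-2\beta v_p(q)$.
This gives (1).

For (2), put $L=2n+1$ and $d_L=\operatorname{lcm}(1,\dots,L)$.
We have $d_L<3^L$ by \cite{Han}, which settles the case $q=1$.
Let $x=a/q$ with $q\ge2$, and let $\Pi=\prod_{|l|\le n}|a+ql|\le q^LL!$.
For $p\nmid q$, at least $\lfloor L/p^e\rfloor$ of the factors are divisible by $p^e$.
Hence
\[
 \max_{|l|\le n}v_p(a+ql)\le v_p(d_L)+v_p(\Pi)-v_p(L!).
\]
The primes dividing $q$ do not divide $\Pi$ and contribute at most $q^L$ to $L!$.
Thus the least common multiple of the $a+ql$ is at most $d_Lq^{2L}$.
\end{proof}

\begin{lem}\label{lem:det}
Consider a rational matrix with $R$ columns, each row of which has a common denominator at most $W$.
Suppose that its $(i,j)$ entry is
\[
 \sum_{\alpha=1}^{\eta}b_{i\alpha}F_{j\alpha}(u_i),
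\]
where $|b_{i\alpha}|\le V$, the coordinates of $u_i\in\C^m$ have modulus at most $1/4$, and the $F_{j\alpha}$ are holomorphic and bounded by $U$ on the unit polydisc.
Put $\omega=(R/2\eta)^{1/m}$.
If $U,V,W\ge1$ and
\[
 2^{(\omega-1)/2}>2^m\eta RUVW,
\]
then the columns are linearly dependent over $\Q$.
\end{lem}
\begin{proof}
Write $F_{j\alpha}=\sum_{\gamma\in\Z_{\ge0}^m}f_{j\alpha\gamma}u^\gamma$, so that $|f_{j\alpha\gamma}|\le U$.
Take any $R$ rows and number them $1,\dots,R$.
The corresponding minor is
\[
 \sum_{(\alpha_1,\gamma_1),\dots,(\alpha_R,\gamma_R)}
 \det(f_{j\alpha_i\gamma_i})_{i,j}\prod_{i=1}^Rb_{i\alpha_i}u_i^{\gamma_i},
\]
and only distinct pairs $(\alpha_i,\gamma_i)$ contribute.
At most $\eta\omega^m=R/2$ pairs have total degree $|\gamma|\le\omega-1$.
Thus $\sum_i|\gamma_i|\ge R(\omega-1)/2$ in each nonzero term, and the minor has modulus at most
\[
 R!\,(UV)^R\,2^{-R(\omega-1)/2}\Bigl(\eta\sum_\gamma2^{-|\gamma|}\Bigr)^R<W^{-R}.
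\]
Its denominator is at most $W^R$, so it vanishes.
\end{proof}

\begin{lem}\label{lem:growth}
Let $\eta_0,\eta_1,\dots$ be positive integers with $\eta_0+\dots+\eta_K\le(K+1)^s$ for all $K$.
If the integer $T$ is large in terms of $s$, then $\eta_0+\dots+\eta_K\ge T\eta_K$ for some $1\le K\le T^2$.
\end{lem}
\begin{proof}
Otherwise each partial sum up to $K=T^2$ exceeds $1+1/T$ times the previous one.
This gives $2^T\le(T^2+1)^s$, which fails for large $T$.
\end{proof}

The next lemma is the difference analogue of the Wronskian argument in Shidlovskii's lemma \cite{Shi}.

\begin{lem}\label{lem:cas}
Let $t=(t_1,\dots,t_m)$, and let $\tau_1,\dots,\tau_m$ be additive maps on $\Q(t)^D$ with $\tau_a(\phi P)=\phi(t+\varepsilon_a)\tau_aP$ for $\phi\in\Q(t)$.
Let $P_e\in\Q(t)^D$ $(e\in\Z_{\ge0}^m)$ satisfy $P_0\ne0$ and $\tau_aP_e=P_{e+\varepsilon_a}$.
Then the matrix with rows $P_e$ $(e\in[D]^m)$ has a nonzero minor $\Delta\in\Q(t)$ with the following property.
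Suppose that all $P_e$ are regular at $t^*\in\C^m$ and that $\Delta(t^*)\ne0$.
If $v\in\C^D$ satisfies $P_e(t^*)\cdot v=0$ for all $e\in[D]^m$, then it does so for all $e\in\Z_{\ge0}^m$.
\end{lem}
\begin{proof}
Let $V_j$ be the $\Q(t)$-span of the $P_e$ with $e_1+\dots+e_m\le j$.
Once $V_j=V_{j+1}$, this space is stable under all $\tau_a$.
Hence $V_D$ contains every $P_e$.
Choose a basis of $V_D$ among the $P_e$ with $e\in[D]^m$, and let $\Delta$ be a nonzero maximal minor of this basis.
By Cramer's rule, every $P_e$ is a combination of the basis with coefficients regular at $t^*$.
\end{proof}

The last lemma adapts the zero estimate of Masser and W\"ustholz \cite{MW}.

\begin{lem}\label{lem:lattice}
Let $m\ge1$, $E\ge2$, and $n>E^m$ be integers, and let $\Delta\in\C[t_1,\dots,t_m]$ be nonzero of total degree at most $En$.
Then the points $x\in\Q^m$ such that $\Delta$ vanishes on $x+[mn]^m$ are covered by at most $m^2E^m$ sets of the form
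\[
 \{x\mid \mu\cdot x\equiv\gamma\bmod\Z\}\qquad(0\ne\mu\in\Z^m,\ \max_a|\mu_a|\le E^{m^2}).
\]
\end{lem}
\begin{proof}
For $0\le j\le m$, let $V_j\subset\C^m$ be the common zero set of the polynomials $\Delta(t+e)$ with $e\in[jn]^m$.
A component of $V_j$ of codimension $c$ is also a component of the zero set of $c$ generic linear combinations of these polynomials.
By B\'ezout's inequality \cite[Example 12.3.1]{Ful}, there are at most $(En)^c$ such components.

Let $x$ be as in the statement.
Then $x+[(m-j)n]^m\subset V_j$.
Let $\delta_j$ be the largest dimension of a component of $V_j$ that meets this set.
Since $m-1\ge\delta_0\ge\dots\ge\delta_m\ge0$, we have $\delta_j=\delta_{j+1}$ for some $j<m$.
Take a component $Z$ of $V_{j+1}$ of this dimension that meets $x+[(m-j-1)n]^m$, and let $c$ be its codimension.
For $e\in[n]^m$, the variety $Z+e$ lies in $V_j$ and meets $x+[(m-j)n]^m$, so it is a component of $V_j$.

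The stabilizer $W=\{w\in\C^m\mid Z+w=Z\}$ is an algebraic subgroup, hence a vector space, of codimension $c'\ge c$.
The number of classes of $[n]^m$ modulo $W$ is at least $(n+1)^{c'}$ and at most $(En)^c$.
Since $n>E^m$, we get $c'=c$, and $Z$ is a coset of $W$.

Renumber the coordinates so that, among all choices of $c$ standard basis vectors, $\varepsilon_1,\dots,\varepsilon_c$ have the determinant of largest modulus in $\C^m/W$.
Then
\[
 \varepsilon_a\equiv\sum_{l=1}^cu_{al}\varepsilon_l\bmod W,\qquad|u_{al}|\le1.
\]
For $a>c$, two of the points $b\varepsilon_a+\sum_{l\le c}e_l\varepsilon_l$ with $b\in[E^c]$ and $e_l\in[n]$ are congruent modulo $W$.
Thus there is an integer $1\le b_a\le E^c$ with $b_au_{al}\in\Z$ for all $l$.
The nonzero integer vector $\mu=b_{c+1}\cdots b_m\,(u_{11},\dots,u_{m1})$ has entries of modulus at most $E^{m^2}$ and annihilates $W$.
Hence $\mu\cdot t$ is constant modulo $\Z$ on $Z+\Z^m$, which contains $x$.

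For fixed $j$ and $c$, each set $Z+\Z^m$ obtained in this way accounts for at least $n^c$ components of $V_j$.
So there are at most $E^c$ of them, and the lemma follows.
\end{proof}

\section{Hurwitz zeta values along progressions}\label{sec:prog}
This section shows that a hypothetical relation stays transcendental under shifts.
It is here that we need all arguments to have the same denominator.
The proof uses discrete residues (see \cite{CS}), and its last step is Okada's theorem \cite{Oka}.
For $\xi\in\Q/\Z$, let $\langle\xi\rangle$ be its representative in $(0,1]$.

\begin{lem}\label{lem:trans}
Let $s\ge1$ and $k_1,\dots,k_s\ge2$.
Let $x_1,\dots,x_s\in\Q$ have denominator exactly $q\ge2$, and assume that the pairs $(k_j,\langle x_j\rangle)$ are distinct.
For nonzero integers $\lambda_j$ and $m_j$, put
\[
 y(u)=\sum_{j=1}^s\lambda_j\zeta(k_j,x_j+m_ju).
\]
If $y(0)\in\Q$, then no nonzero $A\in\Q[u,Y]$ satisfies $A(u,y(u))=0$ for all $u\in\Z_{\ge0}$.
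\end{lem}
\begin{proof}
Let $\sigma_j$ be the sign of $m_j$.
Since $\zeta(k,x+1)=\zeta(k,x)-x^{-k}$, we have
\[
 \rho(u)\coloneqq y(u+1)-y(u)=-\sum_{j=1}^s\frac{\sigma_j\lambda_j}{m_j^{k_j}}\sum_{\xi}\frac{1}{(u+\xi)^{k_j}},
\]
where $\xi$ runs over certain representatives of the $|m_j|$ solutions of $m_j\xi=x_j$ in $\Q/\Z$.

Suppose that $A$ exists.
Take a monic $A_0=Y^e+a(u)Y^{e-1}+\cdots\in\Q(u)[Y]$ of least degree $e\ge1$ with $A_0(u,y(u))=0$ for all large integers $u$.
By minimality, $A_0(u+1,Y+\rho(u))=A_0(u,Y)$.
Hence $e\rho(u)=a(u)-a(u+1)$.
In the partial fraction expansion of such a difference, the coefficients of $(u+\xi)^{-\kappa}$ sum to zero over each class of $\xi$ modulo $\Z$.
Therefore, for every $\kappa\ge2$ and every function $\phi$ on $\Q/\Z$,
\[
 \sum_{j:\,k_j=\kappa}\frac{\sigma_j\lambda_j}{m_j^{\kappa}}\sum_{m_j\xi=x_j}\phi(\xi)=0.
\]
Take $\phi(\xi)=\zeta(\kappa,\langle b\xi\rangle)$ with $b$ prime to $qm_1\cdots m_s$.
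The relation $\sum_{m\xi=x}\zeta(\kappa,\langle\xi\rangle)=m^\kappa\zeta(\kappa,\langle x\rangle)$ for $m\ge1$ gives
\begin{equation}\label{eq:twist}
 \sum_{j:\,k_j=\kappa}\sigma_j^{\kappa+1}\lambda_j\,\zeta(\kappa,\langle b\sigma_jx_j\rangle)=0
 \qquad(b\in(\Z/q\Z)^\times).
\end{equation}
The matrix $(\zeta(\kappa,\langle ab/q\rangle))_{a,b\in(\Z/q\Z)^\times}$ is invertible, because
\[
 \sum_a\chi(a)\zeta(\kappa,\langle ab/q\rangle)=\overline{\chi}(b)\,q^\kappa L(\kappa,\chi)
\]
and $L(\kappa,\chi)\ne0$ for every character $\chi$ modulo $q$.
So the terms of \eqref{eq:twist} cancel in pairs.
That is, the indices split into pairs $j,j'$ with
\[
 \sigma_j=1,\quad\sigma_{j'}=-1,\quad k_{j'}=k_j,\quad x_{j'}\equiv-x_j\bmod\Z,\quad\lambda_{j'}=(-1)^{k_j}\lambda_j.
\]

Now $\zeta(\kappa,\langle x\rangle)+(-1)^\kappa\zeta(\kappa,\langle-x\rangle)=\sum_{n\in\Z}(n+x)^{-\kappa}$ is $(2\pi i)^\kappa$ times a rational function of $e^{2\pi ix}$ with rational coefficients.
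Hence the numbers
\[
 \theta_{\kappa,b}=(2\pi i)^{-\kappa}\sum_{j:\,k_j=\kappa}\lambda_j\zeta(\kappa,\langle bx_j\rangle)
 \qquad(b\in(\Z/q\Z)^\times)
\]
lie in $\Q(e^{2\pi i/q})$ and are Galois conjugates of $\theta_{\kappa,1}$.
Since $y(0)\in\Q$, the sum $\sum_\kappa(2\pi i)^\kappa\theta_{\kappa,1}$ is rational.
The transcendence of $\pi$ gives $\theta_{\kappa,1}=0$, and so $\theta_{\kappa,b}=0$, for all $\kappa$ and $b$.
By the invertibility above, all $\lambda_j$ vanish.
This is a contradiction.
\end{proof}

\section{The number of exceptional moduli}\label{sec:count}
Fix $s\ge1$ and $k_1,\dots,k_s\in\{2,\dots,k\}$.
We prove Theorem \ref{main1} by confining the arguments of the relations to affine families of smaller and smaller dimension.

\begin{defn}
Let $0\le m\le s$ and $B\ge2$ be integers.
A set $S$ of integers in $[2,e^B]$ is an \emph{$(m,B)$-block} if there is a map
\[
 \ell(t)=(\ell_1(t),\dots,\ell_s(t))=c+Mt,
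\]
with $c\in\Q^s$ and $M$ an integer $s\times m$ matrix with entries in $[-B,B]$, such that for each $q\in S$ there are $t_q\in(\Q\cap[0,1))^m$ and $\lambda_q\in(\Z\setminus\{0\})^s$ with the following properties:
\begin{enumerate}
 \item the coordinates of $t_q$ have denominators at most $e^B$,
 \item each $\ell_j(t_q)$ has denominator exactly $q$, and the pairs $(k_j,\langle\ell_j(t_q)\rangle)$ are distinct,
 \item $\sum_{j=1}^s\lambda_{q,j}\zeta(k_j,\ell_j(t_q))\in\Q$.
\end{enumerate}
\end{defn}

Conditions (2) and (3) depend only on $\ell(t_q)$ modulo $\Z^s$.
In particular,
\[
 y_q(i)\coloneqq\sum_{j=1}^s\lambda_{q,j}\zeta(k_j,\ell_j(t_q+i))\in\Q\qquad(i\in\Z^m).
\]
Let $\eta_j(S)$ be the dimension of the space of functions $q\mapsto G(\lambda_q)$ on $S$, where $G\in\Q[\lambda_1,\dots,\lambda_s]$ is homogeneous of degree $j$.
Then $\sum_{j\le K}\eta_j(S)\le(K+1)^s$, and $\eta_j(S)\ge1$ if $S\neq\varnothing$.

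Below, $B$ is large in terms of $s$ and $k$, and we put
\[
 T=B^{2m},\qquad E=2m(T^2+1)^{s+1}B.
\]
The $O$-constants depend only on $s$ and $k$.
The integer $n$ is large in terms of all the data, including $c$, the $\lambda_q$, and the rational numbers $y_q(0)$.

\begin{lem}\label{lem:aux}
Let $S$ be a nonempty $(m,B)$-block with $m\ge1$.
There is $1\le K\le T^2$ such that, for all large $n$, there is $P\in\Q[t,\lambda,Y]$ with the following properties:
\begin{enumerate}
 \item $P$ is homogeneous of degree $K$ in $(\lambda,Y)$ and has degree less than $d\coloneqq KBn$ in each variable $t_a$,
 \item $P(t_q+i,\lambda_q,y_q(i))=0$ for all $q\in S$ and $i\in[2mn]^m$,
 \item the polynomial $P(t,\lambda_q,Y)$ is nonzero for some $q\in S$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\eta_j=\eta_j(S)$ and choose $K$ by Lemma \ref{lem:growth}.
For each $j\le K$, choose monomials $G_{j,1},\dots,G_{j,\eta_j}$ of degree $j$ that are linearly independent as functions on $S$.
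Consider the $R=d^m(\eta_0+\dots+\eta_K)$ polynomials
\[
 \binom{t_1}{\beta_1}\cdots\binom{t_m}{\beta_m}G_{j,\alpha}(\lambda)Y^{K-j}
 \qquad(0\le\beta_a<d,\ 0\le j\le K,\ 1\le\alpha\le\eta_j).
\]
Every nontrivial rational combination of them satisfies (1) and (3).
Form the matrix whose columns are their values at the points in (2).
It suffices to show that Lemma \ref{lem:det} applies to it with $\eta=\eta_K$.

The difference $y_q(i)-y_q(0)$ is an integer combination of numbers $(\langle\ell_j(t_q)\rangle+l)^{-k_j}$ with $l=O(Bn)$.
By Lemma \ref{lem:den}, $y_q(i)$ has denominator at most $\exp(O(B^2n))$, and we may take
\[
 W=\exp(O(Bd+KB^2n))=\exp(O(Bd)).
\]

Put $\Theta(t)=\prod_{j=1}^s\sin(\pi\ell_j(t))^{kK}$.
Substitute $Y=\sum_j\lambda_j\zeta(k_j,\ell_j(t))$ in one of our polynomials.
The result is homogeneous of degree $K$ in $\lambda$.
On $S$, each monomial of degree $K$ is a fixed combination of the $G_{K,\alpha}$.
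Thus the entry in row $(q,i)$ has the form
\[
 \sum_{\alpha=1}^{\eta_K}\frac{G_{K,\alpha}(\lambda_q)}{\Theta(t_q+i)}\,F_\alpha(t_q+i),
\]
where the functions $F_\alpha$ depend only on the column.
The function $\sin(\pi w)^k\zeta(k_j,w)$ is entire and $O(e^{k\pi|\operatorname{Im}w|})$.
Hence the $F_\alpha$ are entire, and on the polydisc $|t_a|\le4(2mn+1)$ they are bounded by
\[
 U=\exp(O(d+KBn))=\exp(O(d)).
\]
We rescale this polydisc to the unit polydisc.
Since $|\Theta(t_q+i)|=|\Theta(t_q)|\ne0$, we may take $V$ independent of $n$.

It follows that $2^m\eta_KRUVW\le\exp(O(Bd))$ for large $n$.
On the other hand,
\[
 \omega=\Bigl(\frac{R}{2\eta_K}\Bigr)^{1/m}\ge d\Bigl(\frac{T}{2}\Bigr)^{1/m}\ge\frac{B^2d}{2}.
\]
As $B$ is large, the hypothesis of Lemma \ref{lem:det} holds.
\end{proof}

\begin{lem}\label{lem:step}
Let $S$ be a nonempty $(m,B)$-block with $m\ge1$, and assume that no row of $M$ is zero.
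Then there is $S'\subset S$ such that
\[
 \sum_{j\le T^2}\eta_j(S')<\sum_{j\le T^2}\eta_j(S)
\]
and the points $t_q$ with $q\in S\setminus S'$ are covered by at most $m^2E^m$ sets as in Lemma \ref{lem:lattice}.
\end{lem}
\begin{proof}
Take $P$ from Lemma \ref{lem:aux}, and let $S'$ be the set of $q\in S$ for which $P(t,\lambda_q,Y)$ is the zero polynomial.
Some coefficient of $P$ with respect to $(t,Y)$ is a form in $\lambda$ of degree at most $K$ that vanishes on $S'$ but not on $S$.
This proves the inequality.

For $e\in\Z_{\ge0}^m$, put
\begin{align*}
 \rho_{j,e}(t)&=\zeta(k_j,\ell_j(t+e))-\zeta(k_j,\ell_j(t))\in\Q(t),\\
 P_e(t,\lambda,Y)&=P\Bigl(t+e,\lambda,Y+\sum_{j=1}^s\lambda_j\rho_{j,e}(t)\Bigr).
\end{align*}
We regard $P_e$ as its vector of coefficients with respect to $(\lambda,Y)$, which lies in $\Q(t)^D$ with $D=\binom{K+s}{s}$.
Lemma \ref{lem:cas} applies, where $\tau_a$ is the above substitution for $e=\varepsilon_a$.
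Let $\Delta$ be the resulting minor.
The functions $\rho_{j,e}$ with $e\in[D]^m$ do not depend on $n$.
Therefore the numerator of $\Delta$ has degree at most $mDd$ plus a constant independent of $n$, and this is at most $En$ for large $n$.

Let $q\in S$ and $i\in[mn]^m$.
All $P_e$ are regular at $t_q+i$, since no $\ell_j(t_q+i)$ is an integer.
Moreover,
\[
 P_e(t_q+i,\lambda_q,y_q(i))=P(t_q+i+e,\lambda_q,y_q(i+e)),
\]
and this vanishes for $e\in[D]^m$ once $n\ge D$.
Suppose that $\Delta(t_q+i)\ne0$.
Then it vanishes for all $e\in\Z_{\ge0}^m$ by Lemma \ref{lem:cas}.
We claim that $q\in S'$.
If not, choose $i'\in i+\Z_{\ge0}^m$ with $P(t_q+i',\lambda_q,Y)\ne0$, and choose $v\in\Z_{\ge0}^m$ such that no coordinate of $Mv$ is zero.
Then
\[
 A(u,Y)=P(t_q+i'+uv,\lambda_q,Y),\qquad y(u)=y_q(i'+uv)
\]
contradict Lemma \ref{lem:trans}.

Thus the numerator of $\Delta$ vanishes on $t_q+[mn]^m$ for every $q\in S\setminus S'$, and Lemma \ref{lem:lattice} gives the covering.
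\end{proof}

\begin{lem}\label{lem:block}
There is a constant $C(m,s)$ such that every $(m,B)$-block has at most $B^{C(m,s)}$ elements when $B$ is large in terms of $s$ and $k$.
\end{lem}
\begin{proof}
We use induction on $m$.
If $m=0$ or a row of $M$ is zero, then some $\ell_j$ is constant.
This determines $q$, so $\#S\le1$.

Otherwise, apply Lemma \ref{lem:step} to $S$, then to $S'$, and so on, keeping the same $\ell$, $t_q$, and $\lambda_q$.
We reach the empty set after at most $(T^2+1)^s$ steps.
Hence $S$ is a union of at most $(T^2+1)^sm^2E^m$ subsets, on each of which $\mu\cdot t_q$ is constant modulo $\Z$ for some $0\ne\mu\in\Z^m$ with $\max_a|\mu_a|\le E^{m^2}$.

Consider one of these subsets, and suppose for instance that $\mu_1\ne0$.
Split it into at most $|\mu_1|$ parts, on each of which $\mu\cdot t_q/\mu_1$ is congruent modulo $\Z$ to a fixed rational number $\gamma$.
On such a part,
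\[
 t_q\equiv\gamma\varepsilon_1+\sum_{a=2}^mt'_{q,a}(\mu_1\varepsilon_a-\mu_a\varepsilon_1)\bmod\Z^m,
\]
where $t'_{q,a}$ is the fractional part of $t_{q,a}/\mu_1$.
Substituting this in $\ell$ gives an affine map in $m-1$ variables whose matrix has entries of modulus at most $2BE^{m^2}$.
The denominators of the $t'_{q,a}$ are at most $e^BE^{m^2}$.

Thus $S$ is a union of at most $B^{C_1}$ sets, each of which is an $(m-1,B^{C_1})$-block, for an integer $C_1$ depending only on $m$ and $s$.
The induction hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For each $(k,r)$-exceptional $q\le H$, choose a relation, discard the zeta values with coefficient zero, and clear denominators.
We obtain
\[
 \sum_{j=1}^s\lambda_{q,j}\zeta(k_j,a_j/q)\in\Q
\]
with $1\le s\le r$ and nonzero integers $\lambda_{q,j}$.
There are $O_{k,r}(1)$ possibilities for $(s;k_1,\dots,k_s)$.
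For each of them, the corresponding moduli form an $(s,B)$-block with $\ell(t)=t$, $t_q=(a_1/q,\dots,a_s/q)$, and any integer $B\ge\log H$.
The theorem now follows from Lemma \ref{lem:block}.
\end{proof}

\section{Linear independence of zeta-star values}\label{sec:star}
This section proves Theorem \ref{main2}.
For part (1), let $I$ be the set of admissible indices of weight at most $k$.
For part (2), let $I=\{\varnothing,(k)\}$.
Put $N=\#I$, and let $f(z)$ be the column vector with entries $f_\bk(z)=\zeta^\star(\bk;z)$ for $\bk\in I$.
The $O$-constants now depend only on $k$.

Separating the terms with $n_r=0$, we find
\begin{equation}\label{eq:shift}
 f_{(k_1,\dots,k_r)}(z+1)=f_{(k_1,\dots,k_r)}(z)-z^{-k_r}f_{(k_1,\dots,k_{r-1})}(z).
\end{equation}
Thus $f(z+1)=A(z)f(z)$, where $A(z)$ is a unipotent triangular matrix over $\Z[1/z]$ that tends to the identity as $z\to\infty$.
Put $U_l(z)=A(z+l-1)\cdots A(z+1)A(z)$.

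The following fact is known (see \cite{Bou}); we include the short proof.

\begin{lem}\label{lem:indep}
The functions $f_\bk$ $(\bk\in I)$ are linearly independent over $\C(z)$.
\end{lem}
\begin{proof}
Suppose that $\sum_\bk p_\bk f_\bk=0$ is a nontrivial relation.
Choose it so that the largest length $r\ge1$ of an index occurring in it is minimal, and then so that the number of indices of length $r$ is minimal.
Normalize $p_{(k_1,\dots,k_r)}=1$ for one of them.
Replace $z$ by $z+1$, use \eqref{eq:shift}, and subtract.
By minimality, the resulting relation is trivial, that is,
\[
 p_\bk(z+1)-p_\bk(z)=\sum_{j\ge1}z^{-j}p_{(\bk,j)}(z+1)
\]
for all $\bk$, where absent coefficients are zero.
Hence the coefficients of length $r$ are constant.
For $\bk=(k_1,\dots,k_{r-1})$, the right-hand side then has exactly one pole.
This is impossible for the difference on the left.
\end{proof}

\begin{lem}\label{lem:fund}
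There is a unipotent matrix $\Lambda(z)$, meromorphic on $\C$, holomorphic for $\operatorname{Re}z>0$, and $O(|z|)$ for $\operatorname{Re}z\ge1$, such that
\[
 \Lambda(z+1)A(z)=\Lambda(z),\qquad\Lambda(z)f(z)=f(1).
\]
\end{lem}
\begin{proof}
For $\operatorname{Re}z\ge1$, the entries of $U_l(z)^{\pm1}$ are $O(\log^N(l+2))$ by unipotence.
Put $\Lambda_l(z)=U_l(1)^{-1}U_l(z)$.
Then
\[
 \Lambda_{l+1}(z)-\Lambda_l(z)=U_{l+1}(1)^{-1}\bigl(A(z+l)-A(1+l)\bigr)U_l(z)
 =O\Bigl(\frac{|z|\log^{2N}(l+2)}{(l+1)^2}\Bigr).
\]
So $\Lambda=\lim_l\Lambda_l$ exists and is $O(|z|)$.
We also have
\[
 \Lambda_l(z+1)A(z)-\Lambda_l(z)=U_l(1)^{-1}\bigl(A(z+l)-1\bigr)U_l(z)\longrightarrow0.
\]
This gives the first identity, and with it the meromorphic continuation.
Finally,
\[
 \Lambda_l(z)f(z)-f(1)=U_l(1)^{-1}\bigl(f(z+l)-f(1+l)\bigr)\longrightarrow0,
\]
because $f_\bk(z+l)=O(\log^N(l+2)/(l+1))$ for $\bk\ne\varnothing$.
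\end{proof}

Call $x\in X(H)$ \emph{bad} if $\lambda f(x)=0$ for some nonzero row vector $\lambda\in\Z^N$.
For each bad $x$, fix such a $\lambda$ and put
\[
 c_x=\lambda\Lambda(x)^{-1}\in\C^N\setminus\{0\},\qquad\lambda_x(z)=c_x\Lambda(z).
\]
By Lemma \ref{lem:fund},
\begin{equation}\label{eq:flat}
 \lambda_x(z)f(z)=c_xf(1)=0,\qquad
 \lambda_x(x+i)=\lambda U_i(x)^{-1}\in\Q^N\quad(i\in\Z_{\ge0}).
\end{equation}

Let $S$ be a set of bad points.
Let $\eta_K(S)$ now be the dimension of the space of functions $x\mapsto G(c_x)$ on $S$, where $G$ is a complex form of degree $K$ in $N$ variables.
Let $h_K(S)$ be the dimension of the space of forms $P(z,\lambda)$ of degree $K$ in $\lambda$ over $\Q(z)$, modulo those for which $P(z,\lambda_x(z))$ vanishes identically for all $x\in S$.

\begin{lem}\label{lem:hilb}
We have $h_K(S)\ge\eta_0(S)+\dots+\eta_K(S)$.
\end{lem}
\begin{proof}
Let $\F$ be the field generated over $\C(z)$ by the entries of $\Lambda$.
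It contains the entries of $f=\Lambda^{-1}f(1)$.
An algebraic function that is meromorphic on $\C$ is rational.
Hence $\C(z)$ is algebraically closed in $\F$, and $\F\otimes_{\C(z)}\F$ is an integral domain.
We view it as an $\F$-algebra through the first factor.

Extension of scalars cannot increase the dimension of a span.
So $h_K(S)$ is at least the dimension of the $\F$-span of the tuples $(G(1\otimes\lambda_x))_{x\in S}$, where $G$ runs over the forms of degree $K$.
This span is unchanged if we replace $1\otimes\lambda_x$ by
\[
 w_x=(1\otimes\lambda_x)(\Lambda^{-1}\otimes1).
\]
The multiplication map $\F\otimes\F\to\F$ sends $w_x$ to $c_x$.
By \eqref{eq:flat}, it sends
\[
 \theta_x\coloneqq w_xf(1)=\sum_{\bk\in I}f_\bk\otimes\lambda_{x,\bk}
\]
to zero, whereas $\theta_x\ne0$ by Lemma \ref{lem:indep}.

For each $j\le K$, choose $\eta_j(S)$ forms $G_{j,\alpha}$ of degree $j$ that are linearly independent on the points $c_x$.
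We claim that the tuples $(\theta_x^{K-j}G_{j,\alpha}(w_x))_{x\in S}$, which lie in our span, are linearly independent over $\F$.
Given a nontrivial relation with coefficients $\phi_{j,\alpha}$, take the largest $j$ that occurs, cancel $\theta_x^{K-j}$, and apply the multiplication map.
We get $\sum_\alpha\phi_{j,\alpha}G_{j,\alpha}(c_x)=0$ for all $x\in S$, contrary to the choice of the $G_{j,\alpha}$.
\end{proof}

Put $B=\lceil\log H\rceil$ and $T=C_2B$, where the integer $C_2$ is large in terms of $k$.

\begin{lem}\label{lem:one}
Let $S$ be a nonempty set of bad points, and let $K\ge1$ satisfy $h_K(S)\ge T\eta_K(S)$.
Put $D=\binom{K+N-1}{N-1}$.
Then there is a form $P(z,\lambda)$ of degree $K$ over $\Q(z)$ such that the number of $x\in S$ with $P(z,\lambda_x(z))\not\equiv0$ is at least $1$ and at most $2DK$.
\end{lem}
\begin{proof}
Let $n$ be large in terms of all the data, and put $d=Kn$.
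Choose $h_K(S)$ monomials $G(\lambda)$ that form a basis of the quotient defining $h_K(S)$.
Consider the matrix whose $R=d\,h_K(S)$ columns are the values of $\binom{z}{\beta}G(\lambda)$, for $0\le\beta<d$, at the points
\[
 (x+i,\lambda_x(x+i))\qquad(x\in S,\ 8n\le i<9n).
\]
The entries of $U_i(x)^{-1}$ are integer polynomials of degree at most $k$ in the numbers $1/(x+l)$ with $0\le l<i$.
By \eqref{eq:flat} and Lemma \ref{lem:den}, each row has a common denominator at most $W=\exp(O(Bd))$.

Expand $G(c_x\Lambda(z))$ in a basis of the $\eta_K(S)$-dimensional space of functions of $x$.
This puts the matrix in the form of Lemma \ref{lem:det}, with $m=1$ and $u=(z-8n)/4n$.
Here $V$ is independent of $n$, and $U=\exp(O(d))$ by Lemma \ref{lem:fund}.
Since $\omega\ge Td/2$ and $C_2$ is large, the columns are dependent.
We obtain $P\in\Q[z,\lambda]$ that vanishes at all the above points.
By the choice of the monomials, $P(z,\lambda_x(z))\not\equiv0$ for some $x\in S$.

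Apply Lemma \ref{lem:cas} to the coefficient vectors of $P_e(z,\lambda)=P(z+e,\lambda U_e(z)^{-1})$.
They are regular for $z>0$, and $P_e(z,\lambda_x(z))=P(z+e,\lambda_x(z+e))$.
The numerator of the resulting minor $\Delta$ has degree at most $DKn$ plus a constant independent of $n$.

Suppose that $\Delta(x+i)\ne0$ for some $8n\le i<9n-D$.
Then $P(z,\lambda_x(z))$ vanishes at $x+i+e$ for all $e\in\Z_{\ge0}$.
This function is holomorphic and of polynomial growth for $\operatorname{Re}z\ge1$.
After division by a power of $z$ it is bounded there, and its zeros violate the Blaschke condition.
Hence it vanishes identically.

So every $x$ with $P(z,\lambda_x(z))\not\equiv0$ gives $n-D$ zeros of $\Delta$, and different $x$ give different zeros.
For large $n$, there are at most $2DK$ such $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} (1)]
Let $S$ be a nonempty set of bad points.
By Lemmas \ref{lem:growth} and \ref{lem:hilb}, Lemma \ref{lem:one} applies with some $K\le T^2$.
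Removing the points with $P(z,\lambda_x(z))\not\equiv0$ decreases $h_K(S)$ and increases no $h_j(S)$.
Thus we can decrease $\sum_{j\le T^2}h_j(S)$ by removing at most $2(T^2+1)^N$ points.
This sum is at most $(T^2+1)^N$.
Repeating the step, we find that there are at most $2(T^2+1)^{2N}=O((\log H)^{4N})$ bad points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} (2)]
Here $N=2$.
Let $S$ be the set of all bad points, and assume that it is nonempty.
By \eqref{eq:flat}, the vectors $c_x$ are proportional to each other, so $\eta_j(S)=1$ for all $j$.
By Lemma \ref{lem:hilb}, Lemma \ref{lem:one} applies with $K=T$ and $D=T+1$.

Again by \eqref{eq:flat}, every $\lambda_x(z)$ is proportional to $(-\zeta(k,z),1)$.
Since $P(z,\lambda_x(z))\not\equiv0$ for one $x\in S$, the same holds for all $x\in S$.
Hence $\#S\le2T(T+1)=O((\log H)^2)$.
\end{proof}

\end{document}
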